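\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[small]{titlesec}
\titleformat{\section}{\large\sc}{\thesection.}{1em}{}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\title{\sc Better-Quasi-Order and Clique-Width of Graph and Permutation Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a hereditary class of graphs or of permutations is better-quasi-ordered if and only if it is well-quasi-ordered and has bounded clique-width. No labels and no finite basis are assumed. The proof also describes all well-quasi-ordered classes of bounded clique-width.
\end{abstract}

\section{Introduction}

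A hereditary class can be tame as an order, by having no infinite antichain, or tame in its structure, by having members that are easily decomposed. Classes of bounded lettericity and geometric grid classes, which Alecu, Ferguson, Kant\'e, Lozin, Vatter, and Zamaraev~\cite{AFKLVZ} showed to be two forms of one notion, are tame in both senses because their members are encoded by words. How much structure does tameness of the order force in general?

Daligault, Rao, and Thomass\'e~\cite{DRT} asked whether every well-quasi-ordered (wqo) graph class has bounded clique-width. Lozin, Razgon, and Zamaraev~\cite{LRZ} gave a counterexample. Duron, M\"ahlmann, and Toru\'nczyk~\cite{DMT} have recently proved that the answer is positive for classes that stay wqo when their vertices are labelled with two labels, and Dumas and Lopez~\cite{DL} have characterized those classes among the classes of bounded clique-width. Labels are a severe restriction, however: they exclude even the linear forests.

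The classical strengthening of wqo that refers only to the order is Nash-Williams's \emph{better-quasi-order} (bqo)~\cite{NW}, and Pouzet has asked whether every hereditary wqo class of finite structures is bqo (see~\cite{Pouzet}). We show that his question and that of Daligault, Rao, and Thomass\'e have the same answer for each individual class.

\begin{theorem}\label{main}
The following are equivalent for a hereditary class $\C$ of graphs or of permutations.
\begin{enumerate}
\item[(a)] $\C$ is bqo.
\item[(b)] The hereditary subclasses of $\C$ are wqo by inclusion.
\item[(c)] $\C$ is wqo and has bounded clique-width.
\end{enumerate}
\end{theorem}

Thus, among wqo classes, bounded clique-width can be recognized from the abstract containment order alone. Every bqo graph class has at most exponentially many $n$-vertex members up to isomorphism, because this is true of classes of bounded clique-width. Pouzet's question has a positive answer for all classes of bounded clique-width, and a negative one for every other wqo class, such as that of~\cite{LRZ}.

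Section~\ref{defs} contains definitions, and Section~\ref{threads} studies a perturbed form of letter graphs. Section~\ref{free} treats classes without these, and Section~\ref{tails} shows how they can sit inside a wqo class. Theorem~\ref{main} is proved in Section~\ref{proof}. Apart from standard results, the one ingredient we import is the Separator Lemma of~\cite{DMT}.

\section{Structures, Width, and Quasi-Orders}\label{defs}

Fix a finite set $\Lambda$ with an involution. A \emph{structure} is a finite set of vertices with a value $r(x,y)\in\Lambda$ for each pair of distinct vertices, such that the involution exchanges $r(x,y)$ and $r(y,x)$. In a graph, $r$ records adjacency. In a permutation, it records the quadrant in which $y$ lies as seen from $x$. Structures are ordered by embeddings, that is, injections preserving $r$, and a \emph{class} is a set of structures closed downward in this order. The \emph{age} of an infinite structure is the class of structures that embed in it.

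The \emph{trace} of a vertex $u$ on a set $X$ is the restriction of $r(u,\cdot)$ to $X$. We say that $u\notin\{x,y\}$ \emph{distinguishes} $x$ from $y$ if $r(u,x)\ne r(u,y)$. We often use the following \emph{exchange rule} for four distinct vertices: if $x$ distinguishes $y$ from $y'$ and $x'$ does not, then $y$ or $y'$ distinguishes $x$ from $x'$.

The \emph{index} of a vertex set $X$ is the number of traces that its members have on its complement. If $X$ has index $N$, its complement has index at most $|\Lambda|^N$. A \emph{layout} is a rooted binary tree whose leaves are the vertices, and its width is the greatest index of the set of leaves below a node. The \emph{width} of a structure is the least width of a layout. For graphs this is within a factor of two of clique-width~\cite{Rao}. For permutations, bounded clique-width means bounded width, which is equivalent to bounded tree-width in the sense of~\cite{AR}.

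An \emph{array} in a quasi-order $Q$ is a locally constant map $f$ to $Q$ from the infinite subsets of an infinite set $M\subseteq\mathbb N$. We \emph{restrict} it by replacing $M$ with an infinite subset. It is \emph{bad} if $f(X)\not\le f(X\setminus\{\min X\})$ for all $X$, and $Q$ is \emph{bqo} if it has no bad array. We need the following facts; see~\cite{Simpson} for the first three.
\begin{enumerate}
\item[(B1)] An array with finitely many values has a constant restriction.
\item[(B2)] The order $\mathbb N$ is bqo, as are finite unions and products of bqos. The downsets of a bqo are wqo by inclusion.
\item[(B3)] Let $<'$ be a well-founded strict order contained in $\le$. For every bad array $f$ there is, on a restriction, a bad array $g\le' f$ which is \emph{minimal}: on no further restriction is there a bad array that is pointwise $<'g$.
\item[(B4)] A wqo in which each element lies below all but finitely many elements is bqo. This is a special case of the theorem that a wqo is bqo if its nonprincipal ideals are~\cite{PS,CP}.
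\end{enumerate}
By (B2), condition (a) of Theorem~\ref{main} implies (b). Also, (b) implies that $\C$ is wqo, as one sees from the subclasses generated by single structures.

\section{Threads and Coils}\label{threads}

An \emph{$s$-thread} is a sequence $v_1,\dots,v_n$ of distinct vertices, with \emph{letters} $c(v_i)$ from an alphabet $\Sigma$ of size at most $s$ and a \emph{decoder} $d:\Sigma^2\to\Lambda$, such that for $i<j$,
\[
r(v_i,v_j)=d(c(v_i),c(v_j))\iff j>i+1.
\]
In a graph, this is a letter graph in which the adjacency of each consecutive pair has been reversed. Such graphs underlie many known antichains~\cite{KLR,ALM,AB,DL}. We assume that all letters of $\Sigma$ are used, and call $d(a,\cdot)$ and $d(\cdot,a)$ the \emph{row} and \emph{column} of $a$. The reverse of a thread is a thread, as is each \emph{factor} (consecutive subsequence). The \emph{word} of a thread lists its letters and the values $r(v_i,v_{i+1})$. With the decoder, it determines the induced structure.

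\begin{observation}\label{arcs}
Given letters for some vertices and a decoder, draw an arc $y\to x$ whenever $r(x,y)\ne d(c(x),c(y))$. Then every shortest directed path, read backward, is a thread.
\end{observation}

Two interior vertices of a thread are \emph{twins} if they have the same letter. The thread is \emph{bare} if no vertex outside it distinguishes two twins. In a bare thread, for $i<j$,
\begin{equation}\label{twins}
\text{twins $v_i,v_j$ are distinguished by $v_{i-1}$ and $v_{j+1}$, and by nothing outside $v_{i-1},\dots,v_{j+1}$.}
\end{equation}
A \emph{$p$-coil} is a bare thread in which every $p$ consecutive vertices carry all of its letters. An end of a coil is \emph{open} if no outside vertex distinguishes it from the interior vertices with its letter, and we then count it as their twin. A coil is \emph{reduced} if any two letters differ in their row, in their column, or in the way some outside vertex sees their interior vertices. Merging letters makes any coil reduced.

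A \emph{run} of two threads is a factor of one that, in one direction or the other, is a factor of the other. Our first two results say that threads are rigid.

\begin{proposition}\label{runs}
Let $P$ be an $s$-thread and $S$ a bare $t$-thread in the same structure. Then $P\cap S$ is a union of runs whose number is bounded in terms of $s$ and $t$.
\end{proposition}
\begin{proof}
Let $P=u_1,u_2,\dots$. Delete the ends of $S$, and then delete $u_1,u_2,\dots$ in turn. At each stage, call the maximal remaining factors of $S$ \emph{gaps}. Give a gap the weight $3^e$, where $e=\sum_a\min(3,n_a)$ and $n_a$ counts its vertices that belong to $P$ and have letter $a$ in $S$. Step $j$ is a \emph{jump} if $u_j$ lies in a gap and is not next to $u_{j-1}$ in $S$. We must bound the number of jumps. No step adds more than $3^{3t}$ to the total weight, and only jumps can increase it. At all but $2s+1$ steps, the $P$-letter of $u_{j-1}$ has occurred twice before, so it suffices to show that such a jump decreases the total weight.

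Let $u_j$ lie in the gap $I$, and suppose it has a twin $u_k$, $k>j$, in the interior of $I$. If $u_h$, $h<j-1$, has the $P$-letter of $u_{j-1}$, then $u_j$ distinguishes $u_h$ from $u_{j-1}$ while $u_k$ does not. Hence either $u_{j-1}$, or both choices of $u_h$, distinguish $u_j$ from $u_k$. By~\eqref{twins}, at most one vertex outside $I$ does so, and it is next to $u_j$. This is a contradiction. So $n_a\le3$ for the letter $a$ of $u_j$, and the step replaces $I$ with at most two gaps of smaller exponent.
\end{proof}

\begin{proposition}\label{prop}
Let $u_{i-p-1},\dots,u_i$ be a run of a thread $P$ and a $p$-coil $S$. Suppose that $u_{i+1}$ exists, and that two further vertices $w$ satisfy $r(u_h,w)=d(c(u_h),c(u_{i+1}))$ throughout the run, where $c$ and $d$ are those of $P$. Then either $u_i$ is a nonopen end of $S$, or $u_{i+1}$ is the next vertex of $S$.

In particular, if $P$ is a $p$-coil of some substructure, a run of length $p+2$ extends in each direction until it reaches a nonopen end of $S$ or at most $2p$ vertices of $P$ remain.
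\end{proposition}
\begin{proof}
If $u_i$ is not a nonopen end, it has a twin $u_h$ in $S$ with $i-p\le h<i$. By the exchange rule, either $u_{i+1}$ or both vertices $w$ distinguish $u_h$ from $u_i$. Outside the run, only the next vertex of $S$ can do so. For the last assertion, take the vertices $w$ among the $2p$ that follow $u_{i+1}$.
\end{proof}

\begin{proposition}\label{glue}
Let $m=3p+2$ and $n>m+3p$. If $S=v_1,\dots,v_n$ is a $p$-coil with $v_1$ open, and $T=v_{n-m},\dots,v_n,y,z$ is a $p$-coil, then $v_1,\dots,v_n,y$ is a $p$-coil with $v_1$ open, for suitable letters.
\end{proposition}
\begin{proof}
First, $y\notin S$. Otherwise $y$ precedes $v_{n-m}$ and has an $S$-twin outside $T$. That vertex, like $y$, would distinguish $v_n$ from an earlier $T$-twin, although $T$ is bare. The same argument then gives $z\notin S$.

Make $S$ reduced, and let $R=v_{n-m+1},\dots,v_{n-p-1}$. Two $T$-twins in $R$ are not distinguished by the first or last $p$ vertices of $S$, nor by any vertex outside $S$, so they have the same $S$-letter. This defines a map $\theta$ from the letters of $T$ onto those of $S$. It respects the decoders, since every ordered pair of $T$-letters occurs nonconsecutively in $R$. Give each of $v_{n-p},\dots,v_n,y$ the image of its $T$-letter under $\theta$. The vertices outside $T$ see each of these as they see its $T$-twins in $R$. So does $v_{n-m}$, apart from its own successor, and so does $z$, apart from $y$. The result follows.
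\end{proof}

A set \emph{splits} a coil if it contains some but not all of its vertices. Put $n_0=(2p+2)(p+3)$.

\begin{proposition}\label{split}
If $X$ splits a $p$-coil of length at least $n_0$, then some vertex of the coil distinguishes two interior twins lying on the other side of the cut. Consequently, a set of index $N$ splits at most $N^2+|\Lambda|^{2N}$ members of any disjoint family of such coils.
\end{proposition}
\begin{proof}
Suppose the first assertion fails. By~\eqref{twins}, an interior vertex with an earlier interior twin on its own side has its successor on that side. So the coil changes sides at most $2p+1$ times, and some $p+3$ consecutive vertices lie on one side. By the same rule and its mirror image, the whole coil then lies on that side.

Each split coil therefore supplies two vertices on one side whose traces on the other side differ, and differ only within that coil. Different coils supply different pairs of traces.
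\end{proof}

\section{Classes without Long Threads}\label{free}

A class is \emph{thread-free} if, for each $s$, the $s$-threads in its members have bounded length. Embeddings of structures with vertex labels from a quasi-order must weakly increase labels.

\begin{theorem}\label{labelled}
If $\D$ is a thread-free class of bounded width and $Q$ is bqo, then the $Q$-labelled members of $\D$ are bqo.
\end{theorem}

For graphs, and with wqo in place of bqo, this is essentially the theorem of Dumas and Lopez~\cite{DL}. The idea of moving vertices along a long branch of a decomposition comes from their work, and that of stratifying relabelling maps from~\cite{DRT}.

\begin{proof}
Let $w$ bound the width. An \emph{expression} is a rooted binary tree with a map $[w]\to[w]$ on each edge and a table $[w]^2\to\Lambda$ at each internal node. Each leaf holds a labelled structure, possibly empty, whose vertices have colours in $[w]$. We call it the \emph{content} of the leaf. Colours are carried upward by the maps. For vertices on different leaves, $r$ is given by the table at their least common ancestor, applied to their colours at its children. The \emph{value} of the expression is the resulting labelled structure, coloured as at the root. Embeddings must preserve colours. An expression has \emph{rank at least $j$} if the composite map along every upward path between two distinct internal nodes has an image of size at least $j$.

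We prove by downward induction on $j$ the following claim. \emph{If an array of expressions of rank at least $j$ for members of $\D$ has a bad array of values, then on some restriction there is a bad array whose terms are substructures of contents of the corresponding expressions.} A layout of width $w$ gives an expression of rank at least $1$ with one vertex per leaf. So the claim for $j=1$ proves the theorem.

For $j=w+1$ there is at most one internal node, and the claim follows from (B1). Let $j\le w$. By (B3), we may assume that our array is minimal with respect to deleting vertices. By (B1) we may assume that each expression has two nonempty leaves, for otherwise we are done. Contracting an initial path to one edge, we may also assume that the root or one of its children has vertices below both of its children.

Mark the root with level $0$. Going downward, mark an internal node with level $i+1$ if its nearest marked ancestor has level $i$ and the map to that ancestor has image size exactly $j$. Choose $K\ge3$ so that $\D$ has no $(w|\Lambda|^w)$-thread of length $K$. Turn each marked node of level $K$ into a leaf, called a \emph{hole}, whose content is the value of the subexpression below it. Write $\kappa(x)$ for the colour of $x$ at the root.

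We process the holes one at a time. Let $t_0,\dots,t_K=t$ be the marked nodes on the path to a hole $t$. The map from $t$ to each $t_i$, $i<K$, has image size $j$. Let $\sigma$ be a right inverse of the map from $t$ to the root, defined on its image. This image contains $\kappa(x)$ for every $x$ below $t_1$. For $y$ outside the hole, let $\delta_y(a)$ be the value of $r(y,x)$ that the expression would assign to a vertex $x$ placed in the hole with colour $\sigma(a)$. For $x$ below $t_1$, draw an arc $x\to y$ if $y$ is outside the hole and $r(y,x)\ne\delta_y(\kappa(x))$.

If $x$ is below $t_{i+1}$, its colour at $t_i$ lies in the image of the map from $t$ to $t_i$, and the map to the root is injective on this image. So $x$ has the same colour at $t_i$ as a vertex in the hole with colour $\sigma(\kappa(x))$. Hence every arc from $x$ ends below $t_i$. A shortest directed path from the hole to a vertex not below $t_2$ would thus have at least $K$ vertices. As in Observation~\ref{arcs}, it would be a thread with letters $(\kappa(y),\delta_y)$. Therefore the set $M$ of vertices reachable from the hole lies below $t_2$.

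Move every $x\in M$ into the hole, with colour $\sigma(\kappa(x))$. Since no arc leaves $M$, the value of the expression is unchanged. Other contents only lose vertices, and no vertex leaves the subtree of $t_2$. Once all holes are processed, each holds a \emph{proper} substructure of the value, coloured by a function of $\kappa$.

Cutting the tree at its marked nodes gives $K$ layers of expressions of rank at least $j+1$. Apply the inductive hypothesis to these layers in turn, using (B1) to fix the kind of leaf selected. We obtain a bad array of substructures either of original contents, as required, or of the contents of holes. In the second case we may take $\sigma$ constant by (B1), and the array stays bad when coloured by $\kappa$. This contradicts minimality.
\end{proof}

\section{Tails in Well-Quasi-Ordered Classes}\label{tails}

A wqo class need not be thread-free, as the linear forests and the spirals of Brignall, Engen, and Vatter~\cite{BEV} show. In both examples the long threads lead to dead ends. We prove that this always happens.

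\begin{theorem}\label{structure}
Let $\C$ be a class of structures satisfying (b) or (c). There are an integer $p$ and a finite set $\Omega$ of infinite words, each with a decoder and each with a bqo set of factors, such that every $G\in\C$ has a partition into single vertices and $p$-coils of length at least $n_0$, called \emph{tails}, with the following properties.
\begin{enumerate}
\item[(i)] Each tail either has two open ends and a word that is a factor of a member of $\Omega$, or has an open last vertex and a word that is a prefix of a member of $\Omega$. In the second case its first vertex is called its \emph{root}.
\item[(ii)] The number of parts met by an $s$-thread is bounded in terms of $s$ and $\C$.
\end{enumerate}
\end{theorem}

Here words are ordered by the factor relation. Throughout this section $\C$ is wqo.

\subsection{Finding coils}

A thread $P$ is \emph{padded} if, for each of its letters $a$, two outside vertices $u$ satisfy $r(v,u)=d(c(v),a)$ for all $v\in P$, and two satisfy $r(u,v)=d(a,c(v))$ for all $v\in P$. A factor that avoids the first three and last three occurrences of each letter is padded.

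\begin{proposition}\label{gaps}
For every $t$ there is an $N$ with the following property. In a member of $\C$, let $P$ be a padded $t$-thread in which no two letters have the same row and column, and let $U$ be a set of at most $t$ other vertices. The \emph{type} of a vertex of $P$ is its letter together with its trace on $U$. If the two vertices flanking a factor $F$ are interior and have types not occurring in $F$, then $|F|<N$.
\end{proposition}
\begin{proof}
Otherwise take examples with $|F|\to\infty$ and with as few types in $F$ as possible. For some $p$, every $p$ consecutive vertices of each $F$ carry all its types, since a long factor missing a type extends to an example with fewer types. Let $H$ consist of the factor $x'xFyy'$, the padding, and $U$. With types as letters, $F$ is a $p$-coil of $H$, and $|H\setminus F|$ is bounded.

As $\C$ is wqo, we may assume $H\subseteq H'$ for two examples, with $F$ long and $|F'|>3|H|$. By Proposition~\ref{runs}, $F$ and $F'$ have a run of length $p+2$. In one direction, say toward $y$, the coil $F'$ continues for more than $|H|$ vertices. By Proposition~\ref{prop} and the padding, the run extends through $y'$. So $y$ has an $F'$-twin $v\in F$ among the $p$ preceding vertices. By~\eqref{twins}, neither the padding nor $U$ distinguishes $v$ from $y$. They therefore have the same type, a contradiction.
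\end{proof}

\begin{proposition}\label{coils}
For every $s$ there is a $p$ such that, for every $\ell$, each sufficiently long $s$-thread in a member $G$ of $\C$ has a factor of length $\ell$ that is a $p$-coil of $G$, for suitable letters. If $\C$ satisfies (b) or (c), then $p$ can be chosen independently of $s$.
\end{proposition}
\begin{proof}
Pass to a long padded factor $P$, and merge letters with the same row and column. Take $N$ from Proposition~\ref{gaps} with $t=\max(s,4)$, and let $W$ be a central factor of length $N$. Suppose two pairs of vertices outside $P$ each agree on $W$, while one pair disagrees at an interior vertex before $W$ and the other at one after $W$. The maximal factor around $W$ on which both pairs agree would contradict Proposition~\ref{gaps}. So on the interior vertices to one side of $W$, the vertices outside $P$ have at most $|\Lambda|^N$ traces.

Let $U$ contain one vertex for each of these traces, and apply Proposition~\ref{gaps} again. Consecutive occurrences of each type are at distance at most some $p=p(s)$. Any factor on that side which avoids the first and last occurrence of each type is a $p$-coil of $G$.

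For the last assertion it suffices to find $s_0$ such that, for every $s$, long $s$-threads in $\C$ have long factors that are $s_0$-threads.

Assume (b). Among the subclasses of $\C$ that are ages of infinite threads over finite alphabets, finitely many are minimal. Let $s_0$ bound their alphabets. If our claim failed for $s$ and $\ell$, K\"onig's lemma would give an infinite $s$-thread, with age in $\C$, none of whose factors of length $\ell$ is an $s_0$-thread. But its age contains arbitrarily long $s_0$-threads, and a thread is bare in itself. This contradicts Proposition~\ref{runs}.

Assume (c), with width at most $w$. By the first assertion we need only consider a long coil. Divide it into factors of length $n_0$, and take a set of index at most $w$ containing between one and two thirds of its vertices. By Proposition~\ref{split}, many of these factors lie wholly on each side. So the decoder has at most $w$ distinct rows or at most $w$ distinct columns. Merging letters leaves at most $s_0=w|\Lambda|^w$.
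\end{proof}

\subsection{Comparing coils}

Fix this uniform $p$, and put $b=2p+1$. Let $S^\circ$ be obtained from the coil $S$ by removing $b$ vertices at each end. For a fixed $q$, a \emph{pair} $(H,S)$ consists of $H\in\C$ and a reduced $p$-coil $S$ of $H$, with letters in $[p]$, such that $|H\setminus S|\le q$ and $|S^\circ|>2p$. Write $(H,S)\preceq(H',S')$ if some embedding $H\to H'$ maps $S^\circ$ onto a factor of $S'^\circ$, preserving direction and letters.

\begin{proposition}\label{pairs}
For each $q$, the pairs are wqo by $\preceq$.
\end{proposition}
\begin{proof}
Given a sequence $(H_i,S_i)$, we may assume that $H_1\subseteq H_2\subseteq\cdots$, that $S_1$ is very long, that $|S_{i+1}|>3|H_i|$, and that the alphabets agree. For $i<j$, all but $q$ vertices of $S_i$ lie in $S_j$, in boundedly many runs. Call a maximal run \emph{long} if it has at least $4p+2$ vertices. In each direction, a long run stops at an end of $S_j$ or within $2p$ of the end of $S_i$, and it cannot contain both ends of $S_j$. Hence there are one or two long runs. If there are two, then $S_i$ leaves $S_j$ at one end and reenters at the other.

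There cannot be two long runs for both $(i,j)$ and $(j,k)$, where $i<j<k$. Indeed, the two runs of $S_i$ in $S_j$ would then each share at least $p+2$ consecutive vertices with one of the two runs of $S_j$ in $S_k$, and these lie at opposite ends of $S_k$. The first shared run heads toward the middle of $S_k$, so it continues until at most $2p$ vertices of $S_i$ remain. It therefore meets the second, although $S_k$ is too long for this. By Ramsey's theorem we may assume that there is always exactly one long run. It omits boundedly many vertices of $S_i$.

On a subsequence, all the $S_j$ have the same direction relative to $S_1$. Number each $S_j$ by consecutive integers $a_j,\dots,z_j$, consistently with $S_1$. The numberings then agree on all long runs. The $a_j$ are bounded above and the $z_j$ below, so we may assume that the intervals $[a_j,z_j]$ are increasing. Now the long run of $S_i$ in $S_j$ omits at most $2p$ vertices at each end of $S_i$, and $S_i^\circ$ is a factor of $S_j^\circ$.

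By~\eqref{twins}, two $S_j$-twins in $S_i^\circ$ are not distinguished by the first or last $p$ vertices of $S_i$, nor by any vertex outside $S_i$. As $S_i$ is reduced, they have the same $S_i$-letter. We get a surjection, hence a bijection, from the letters of $S_j$ to those of $S_i$. If $S_i$ and $S_j$ have the same bijection to the letters of $S_1$, then $(H_i,S_i)\preceq(H_j,S_j)$.
\end{proof}

\begin{proposition}\label{ends}
There is a finite set $\Omega$ of infinite words with bqo sets of factors such that, for every sufficiently long $p$-coil $A$ of a member $G$ of $\C$, the factor $A^\circ$ extends to a $p$-coil $T(A)$ of $G$ satisfying Theorem~\ref{structure}(i). Moreover, no $p$-coil with $T(A)$ as a factor has more than $|T(A)|+2b$ vertices.
\end{proposition}
\begin{proof}
Let $S$ be a longest $p$-coil of $G$ with $A^\circ$ as a factor, and make it reduced. Put $X_0=S$. Obtain $X_{k+1}$ from $X_k$ by adding one outside vertex for each trace that occurs on $X_k$. Let $H=X_J$, where $J=2b+2$. Then $|H\setminus S|$ is at most a constant $q$, and $(H,S)$ is a pair.

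By Proposition~\ref{pairs}, the pairs arising in this way form finitely many directed sets. We may ignore those in which $|S|$ is bounded. Each of the others has a cofinal chain of pairs $(H',S')$, along which the words of $S'^\circ$ grow to an infinite word $\omega$. If $\omega$ has an end, reverse everything if necessary so that this is its beginning. Then pass to a subchain on which $S'^\circ$ starts there and the first $b+1$ vertices of $S'$ have a fixed word, and extend $\omega$ by these. Let $\Omega$ consist of the resulting words.

Each long factor of $\omega$, apart from those starting in its first $b$ positions, is the word of $R^\circ$ for some pair $(H'',R)$ with the same $q$: take a factor $R$ of some $S'$, together with $H'\setminus S'$. So the factors of $\omega$ are wqo. On a half-line of $\omega$, the minimal factors that occur only finitely often form an antichain, so beyond some point every factor recurs. It does so with bounded gaps, because the words stretching from one occurrence to the next form an antichain. By (B4), the factors beyond this point are bqo. The factors meeting the remaining finite portion of $\omega$ are a monotone image of a subset of $\mathbb N^2$. Thus the factors of $\omega$ are bqo.

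Return to $A$. We may assume $H\subseteq H'$, witnessing $(H,S)\preceq(H',S')$, where $S'$ extends more than $|H|$ vertices beyond $S^\circ$ in each direction in which $\omega$ is infinite. Let $T$ be the maximal factor of $S'$ that contains $S^\circ$ and lies in $H$. It is a $p$-coil of $H$. Each of its ends is open in $H$, unless that end is the first vertex of $S'$ and corresponds to the beginning of $\omega$.

Suppose a factor $I\supseteq S^\circ$ of $T$ lies in $X_k$, where $k<J$. The next vertex of $T$ is the only vertex of $H\setminus I$ distinguishing the end of $I$ from its nearest twin in $I$, so it lies in $X_{k+1}$. Hence the factor $T'$ of $T$ that extends at most $J-1$ vertices beyond $S^\circ$ on each side lies in $X_{J-1}$. Since $H$ represents all traces on $X_{J-1}$, the thread $T'$ is a $p$-coil of $G$, and any end of $T'$ that is open in $H$ is open in $G$.

Each nonopen end of $T'$ lies at least $b$ vertices beyond $S^\circ$. By Proposition~\ref{prop}, applied to $A$ and $T'$, the coil $T'$ has $A^\circ$ as a factor. Therefore $|T'|\le|S|=|S^\circ|+2b$, and since $J-1>2b$ we have $T'=T$. Take $T(A)=T$. The last assertion holds because $|S|\le|T|+2b$.
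\end{proof}

\subsection{Choosing disjoint tails}

\begin{proof}[Proof of Theorem~\ref{structure}]
By Proposition~\ref{runs}, there is a $k$ such that two $p$-coils with more than $k$ common vertices have a run of length $3p+3$. Consider all $p$-coils $A$ of $G$ longer than a large constant. Among the coils $T(A)$, choose a maximal family in which any two share at most $k$ vertices.

Every $T(A)$ has a run of length $3p+3$ with a chosen coil $T$. This run extends until at most $2b+1$ vertices of $T(A)$ remain in each direction. Otherwise it would stop at the root of $T$, and Proposition~\ref{glue} would lengthen $T$ by $2b+1$ vertices, contrary to Proposition~\ref{ends}. So all but boundedly many vertices of $A$ form a run with a chosen coil.

Next let $T_1,T_2$ be distinct chosen coils. Within a bounded distance of its beginning, $T_1$ has a factor $F$ of $p+1$ interior vertices outside $T_2$. Let $x\in T_1\cap T_2$ come after $F$ and not be the root of $T_2$. Then $x$ distinguishes its predecessor $y$ in $T_1$ from an earlier twin $y'\in F$. Within distance $(k+1)p$ in $T_2$, it has a twin $x'\notin T_1$, which does not distinguish them. Since $y'\notin T_2$, the exchange rule shows that $y$ distinguishes $x$ from $x'$. Hence $y$ lies in $T_2$, within distance $(k+1)p+1$ of $x$. Repeating this at most $k$ times leads to the root of $T_2$. If $T_1$ has no root, the same argument applies before $F$.

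Thus every common vertex is within a bounded distance of a root. Removing a fixed number of initial vertices from each rooted coil makes the family disjoint. These are our tails, and (i) holds once we add the corresponding suffixes to $\Omega$.

For (ii), Proposition~\ref{coils} now gives an $L$ such that every $s$-thread of length $L$ has a run of length $2p+2$ with a tail. Suppose an $s$-thread $P$ meets very many parts. For each letter, mark its last occurrence and its last occurrence outside the part containing that one, and do likewise for first occurrences. Some unmarked factor $P'$ meets at least $L+4$ parts. In $P'$ choose $L$ consecutive vertices that are preceded by vertices of two different parts, and followed by vertices of two different parts. They contain a run of length $2p+2$ with a tail $T$. Extend it to a maximal factor $I$ of $P$ contained in $T$.

Both vertices flanking $I$ lie in $P'$. One end $v$ of $I$, say the last, is not the root of $T$, so it has a $T$-twin $v'$ earlier in $I$. The successor $u$ of $v$ is unmarked, so some later $u'\notin T$ has the same $P$-letter. Then
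\[
r(v,u)=r(v',u)=r(v',u')=r(v,u'),
\]
contrary to the definition of a thread.
\end{proof}

\section{Proof of the Main Result}\label{proof}

Let $\C$ satisfy (b) or (c), and fix the partitions of Theorem~\ref{structure}.

\subsection{Cores and quotients}

Colour the vertices of each tail by their letters, giving a root a colour of its own. A part with one vertex has one colour. Between two parts, $r$ depends only on colours. The \emph{quotient} of $G$ is the structure whose vertices are the parts, in which the value on two parts is this table of values. The \emph{core} of $G$ is the substructure obtained by keeping only the first $n_0$ vertices of each tail. By (ii), the cores generate a thread-free class.

\begin{proposition}\label{quot}
The quotients generate a thread-free class. If the cores have bounded width, then so do the quotients, and so does $\C$.
\end{proposition}
\begin{proof}
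Let $T_1,\dots,T_n$ be a thread in a quotient. We may refine its letters to record the colours present in each part, and assume that it is padded. Give each vertex of $T_i$ the letter consisting of its colour and the letter of $T_i$. The decoder of the thread yields a decoder for these letters. Consider the arcs of Observation~\ref{arcs}. There is an arc from $T_{i+1}$ to $T_i$, and none from $T_j$ to $T_i$ for $j>i+1$.

Each tail is strongly connected. Indeed, if no arc leads from a subset of the tail to the rest of it, then $r$ between the two sets depends only on letters, so by Proposition~\ref{split} one of them is empty. A shortest directed path from $T_n$ to $T_1$ is therefore a thread of $G$, with boundedly many letters, that meets all $n$ parts. By (ii), $n$ is bounded.

Now take a layout of a core, and move the vertices of each shortened tail to one of their leaves. By Proposition~\ref{split}, the set below each node changes by boundedly many vertices, so its index stays bounded. This gives a layout of the quotient of bounded width. We obtain one of $G$ by expanding each leaf along its tail, because the prefixes of a tail have index at most $p+2$.
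\end{proof}

\begin{proof}[Proof that (c) implies (a)]
Label each tail in the quotient by its member of $\Omega$, by whether it has a root, and by its word. Compare words by the prefix order for rooted tails and by the factor order otherwise. Give single vertices a separate label. These labels form a bqo. An embedding of labelled quotients induces a colour-preserving embedding of each part into its image, and hence an embedding of the original structures. Theorem~\ref{labelled} and Proposition~\ref{quot} now show that $\C$ is bqo.
\end{proof}

By Proposition~\ref{quot}, it remains to show that a thread-free class $\D$ of graphs or permutations satisfying (b) has bounded width.

\subsection{Ribbons}

A \emph{ribbon} is an infinite structure on $\mathbb Q\times I$, where $I$ is an interval of integers, with the following properties. The value $r((s,i),(t,j))$ depends only on $i$, $j$, and the sign of $t-s$. It is independent of this sign when $|i-j|>1$, but not when $|i-j|=1$. We call $t$ the \emph{height} and $j$ the \emph{layer} of $(t,j)$. The link between two consecutive layers is \emph{ordered} if the values for $s<t$ and $s>t$ differ, and \emph{matched} otherwise. In a permutation all links are ordered. Note that
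\begin{equation}\label{between}
\parbox{0.85\textwidth}{a vertex distinguishing two vertices of one layer lies in that layer or an adjacent one, at a height weakly between theirs.}
\end{equation}
Ribbons are infinite versions of the patterns of Brignall and Cocks~\cite{BC}. In~\cite{DMT}, antichains are made from these by labelling the end layers. We follow the same propagation argument, but without labels we must hold the ends in place by infinite sets.

\begin{proposition}\label{ribbons}
If $\D$ is a thread-free class of graphs or permutations satisfying (b), then the ribbons with age in $\D$ have boundedly many layers.
\end{proposition}
\begin{proof}
Otherwise, by compactness, there is such a ribbon with $I=\mathbb Z$ that has either infinitely many ordered links or none.

\emph{Infinitely many ordered links.} Choose $a$ and $z>a+2$ such that the first and last links between layers $a$ and $z$ are ordered. Let $A$ consist of all of layers $a$ and $z$, and the vertices of heights $1,\dots,m$ in the layers between, where $m$ is large in terms of $z-a$. Let $A'$ be built in the same way with more layers. We show that the age of $A$ is not contained in that of $A'$, which contradicts (b).

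If it were, then since $A'$ has finitely many vertices outside its end layers, we could embed the middle layers of $A$, together with vertices $x_t$ of layer $a$ and $y_t$ of layer $z$ of heights in $(t,t+1)$ for $t\in[m]$, so that all $x_t$ and $y_t$ land in end layers. Choose a large set of indices $t$ for which the $x_t$ land in the same end layer $E$, at monotone heights. Divide it into a lower set $K_1$, a middle index $t_0$, and an upper set $K_2$.

Suppose that, in some layer, the vertices with indices in a set $K$ land in one layer of $A'$. For each nonextreme $t\in K$, the vertex with index $t$ in the next layer distinguishes two of them. By~\eqref{between}, a third of these vertices land in a common layer, at most one step away and within the same range of heights. Starting from $K_i$, we eventually reach a vertex $y^{(i)}$ of layer $z$. It lands in $E$, because the other end is too far away, and it lands within the range of heights of the images of $x_t$, $t\in K_i$.

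The vertex $(t_0,a+1)$ sees the $x_t$ with $t\in K_1$ in one way and those with $t\in K_2$ in another. Its image therefore distinguishes the images of $y^{(1)}$ and $y^{(2)}$. This is impossible, since layers $a+1$ and $z$ are not adjacent.

\emph{No ordered links.} The ribbon is now a graph. Let $\rho(i,j)$ be the adjacency between vertices of different heights in layers $i$ and $j$. On every half-line, the functions $\rho(i,\cdot)$ have infinitely many restrictions, for otherwise the vertices of height $0$ there would form an infinite thread over a finite alphabet. So for every $N$ there are layers $e_1,\dots,e_4$ such that $\rho(e_1,\cdot)$ and $\rho(e_2,\cdot)$ agree on $[0,N]$ but differ later, while $\rho(e_3,\cdot)$ and $\rho(e_4,\cdot)$ agree on $[0,N]$ but differ earlier. For $v$ in layer $i$ put $\chi_k(v)=\rho(e_k,i)$, and call $v$ \emph{special} if $\chi_1(v)\ne\chi_2(v)$ or $\chi_3(v)\ne\chi_4(v)$. Let $a<0$ and $z>N$ be the nearest special layers.

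Let $A$ consist of the vertices of heights $1,\dots,10$ in layers $a,\dots,z$, together with four \emph{probes}: infinite subsets of the layers $e_k$, all of whose heights are distinct and new. No vertex distinguishes two vertices of one probe.

By (b), there is a sequence of such graphs, with $z-a$ increasing, whose ages are increasing. An inclusion of ages yields an embedding $\phi:A\to A'$ taking probe $k$ into some probe $g(k)$: embed a large finite part, retain two vertices of each probe that land in a common probe, and extend. Composing these embeddings and applying Ramsey's theorem, we may assume that $g$ is the same for all pairs, so that $g\circ g=g$. Now $\chi_k(v)=\chi'_{g(k)}(\phi(v))$. The same identity for the next embedding gives $\chi'_{g(k)}=\chi'_k$. Hence $\phi$ takes special vertices to special vertices.

Any two of the ten vertices of layer $a$ are distinguished, so at most one lands in each probe, and three land in one end layer of $A'$. Each of these three is distinguished from the other two by the vertex of its own height in the next layer. As all links are matched, the same holds for their images. Inductively, the images advance one layer at a time, each keeping its height. So three vertices of layer $z$ land in a middle layer of $A'$, which is not special. This is a contradiction.
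\end{proof}

\subsection{Bounding the width}

An \emph{$(m,n)$-pattern} is a graph on $[m]\times[n]$ in which each layer is a clique or co-clique, nonconsecutive layers are complete or anticomplete to each other, and adjacency between consecutive layers is given by one of the relations $=,\ne,\le,\ge,<,>$ on heights. A set of graphs is \emph{pattern-free} if, for some $m$ and $n$, none of them has an induced $(m,n)$-pattern. The \emph{rank} between two vertex sets is that of their adjacency matrix over $\mathbb F_2$.

\begin{theorem}[Duron, M\"ahlmann, and Toru\'nczyk~{\cite[Separator Lemma]{DMT}}]\label{sep}
For every pattern-free set of graphs there is a $k$ such that, for every $m$ and every sufficiently large vertex set $X$ in one of the graphs, the vertices can be partitioned into sets $P_1,\dots,P_m$, each meeting $X$, so that for every $i$ the rank between $\bigcup_{j<i}P_j$ and $\bigcup_{j>i}P_j$ is at most $k$.
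\end{theorem}

We also use the theorem of Oum and Seymour~\cite[Theorem~5.2]{OS} that a graph of rank-width greater than $t$ has a \emph{well-linked} set $W$ of size $t$: every cut with at least $h$ vertices of $W$ on each side has rank at least $h$.

\begin{proof}[Proof that (b) implies (c)]
Let $\D$ be the class generated by the cores. It is thread-free and satisfies (b). For a graph $G$ put $G^+=G$, and call its vertices \emph{points}. For a permutation $G$, let $G^+$ be the bipartite graph whose vertices are its points and the vertical and horizontal lines through them. Join each point to the vertical lines weakly to its right and the horizontal lines weakly above it.

The graphs $G^+$ for $G\in\D$ are pattern-free. For graphs this follows from Proposition~\ref{ribbons} by compactness. For permutations, suppose there are arbitrarily large patterns. By Ramsey's theorem we may assume that each layer consists of vertices of one kind, and that the relative position of any two underlying points depends only on their layers and the order of their heights. In each coordinate, two layers are then either separated or interleaved, and interleaving is an equivalence relation. Layers of points and of lines alternate, and each layer of lines is interleaved, in its own coordinate, with exactly the neighbouring layers of points. So the directions of the lines alternate, and the layers of points other than the first and last are interleaved only with their neighbours. They yield arbitrarily long ribbons, contrary to Proposition~\ref{ribbons}.

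Suppose some $G^+$ has a very large well-linked set $W$. Apply Theorem~\ref{sep} to the set of points underlying $W$, with $m$ large. Let $X_i$ be the set of points in $P_1\cup\dots\cup P_i$, and let $Y_i$ be the set of points outside $X_{i+2}$. We claim that the members of $X_i$ have at most $N$ traces on $Y_i$ in $G$, where $N$ depends only on $k$. This is clear for graphs. For permutations, suppose $x_1,y_1,\dots,x_h,y_h$ alternate between $X_i$ and $Y_i$ in one coordinate. The corresponding lines through the $x_j$ have distinct neighbourhoods in $X_i$ and in $Y_i$. At most $2^k$ of them lie in $P_1\cup\dots\cup P_{i+1}$, and at most $2^k$ lie elsewhere. So there are boundedly many alternations, and the claim follows.

Number these traces by maps $\kappa_i:X_i\to[N]$. For $i<j$ there is a map $f_{ij}$ with $\kappa_j=f_{ij}\circ\kappa_i$ on $X_i$. By Ramsey's theorem there are many indices $i_1<i_2<\cdots$, at least two apart, on which $f_{ij}$ is a constant map $f$. Partition the points into blocks $B_a=X_{i_a}\setminus X_{i_{a-1}}$, the last block taking all that remain. Give $x\in B_a$ the letter recording $f(\kappa_{i_a}(x))$ and the way $x$ sees each fibre of $\kappa_{i_{a-2}}$, where these are defined. The number $s$ of letters depends only on $k$, and there is a decoder giving $r(x,y)$ whenever $x\in B_a$ and $y\in B_{a'}$ with $a'\ge a+3$.

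Each arc of Observation~\ref{arcs} therefore goes back at most two blocks. Since $\D$ is thread-free, the set $Z$ of points reachable from the last third of the blocks misses the first third. No arc leaves $Z$, so $r$ between $Z$ and its complement depends only on letters. Placing each line with its point gives a cut of $G^+$ of rank at most $3s$, with more than $3s$ vertices of $W$ on each side. This is a contradiction.

So the graphs $G^+$ have bounded rank-width. A cut of bounded rank in $G^+$ induces a set of bounded index in $G$, by the same count of alternations. Hence $\D$ has bounded width, and by Proposition~\ref{quot} so does $\C$. This completes the proof of Theorem~\ref{main}.
\end{proof}

\section{Concluding Remarks}

Theorem~\ref{structure} and Proposition~\ref{quot} describe every bqo class of graphs or permutations. Its members arise from a class that is bqo even with labels, by substituting tails cut from finitely many infinite words, each eventually uniformly recurrent.

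Sections~\ref{threads} to~\ref{tails}, and the implication from (c) to (a), hold for arbitrary binary structures, including tournaments and posets. We used graphs and permutations only in the last two subsections, and we expect Theorem~\ref{main} to hold for all binary structures. The main missing ingredient is Theorem~\ref{sep} in that generality.

The wqo classes of unbounded clique-width remain to be described. By Theorem~\ref{main}, each of them has an infinite antichain of subclasses. It would be interesting to know whether they too can be assembled from a few basic kinds of pieces.

\end{document}
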